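# Compact conformally flat and Bochner-flat Hermitian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the compact conformally flat Hermitian manifolds of complex dimension $n\ge3$. Up to a conformal change, each is either a Hopf manifold or a finite quotient of a flat torus whose complex structure is a twistor family over an abelian variety. In particular we determine all orthogonal complex structures on flat tori, a problem that was open for $n\ge4$. We then classify the compact Hermitian manifolds of dimension $n\geq 3$ with vanishing Bochner tensor, with no Kähler or locally conformally Kähler assumption. The main tool is a theorem that produces continuous symmetries from the monodromy of a compact non-Moishezon manifold.

## 1. Introduction

Manifolds are connected, and "conformally flat" means locally conformally flat. An *orthogonal complex structure* is an integrable almost complex structure compatible with the metric.

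Let $(M,g,J)$ be a Hermitian manifold of complex dimension $n\ge3$, with fundamental form $\omega$. A Penrose transform requires an integrable twistor space, and there are two classical cases.

* The Riemannian twistor space $Z(M)$ is integrable exactly when $g$ is conformally flat [OR]. Its Penrose transform is due to Murray [Mu].
* The Grassmann bundles $Z_k(M)\subset Z(M)$, $0<k<n$, are integrable almost complex submanifolds exactly when $g$ is locally conformal to a Bochner–Kähler metric [OR, I]. Their Penrose transform is due to Inoue [I].

We determine which compact Hermitian manifolds occur.

Both cases belong to one class. We call $M$ **Bochner-flat** if its Riemannian curvature satisfies
$$R(a,b,a,b)=g(a,a)P(b,b)+g(b,b)P(a,a)-2g(a,b)P(a,b)+\omega(a,b)\phi(a,b)\tag{1}$$
for some symmetric tensor field $P$ and real 2-form $\phi$. Equivalently, $R$ is orthogonal to every curvature tensor whose Ricci and $*$-Ricci contractions vanish. This is the vanishing of the Bochner tensor of Tricerri and Vanhecke [TV]. The condition is conformally invariant, and for Kähler metrics it is Bochner's condition. The case $\phi=0$ is conformal flatness.

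### The models

For an even-dimensional Euclidean space $V$, let $Z(V)$ be the set of linear orthogonal complex structures on $V$. Taking $(0,1)$-spaces identifies it with the projective variety of maximal isotropic subspaces of $V_{\mathbb C}$.

**Twistor tori.** Let $\mathbb T=\mathbb R^{2n}/L$ be a flat torus, and let $V\subset\mathbb R^{2n}$ be an even-dimensional subspace spanned by lattice vectors. Let $p:\mathbb T\to B=\mathbb R^{2n}/(V+L)$ be the projection. Suppose that $J_0\in Z(V^\perp)$ makes $B$ an abelian variety, possibly a point, and let $f:B\to Z(V)$ be holomorphic. Then
$$J_x=f(p(x))\oplus J_0$$
is an orthogonal complex structure on $\mathbb T$. It is Kähler exactly when $f$ is constant. We call $(\mathbb T,J)$ a *twistor torus*. The construction goes back to Blanchard, and in this metric form to Borisov, Salamon and Viaclovsky [BSV].

**Similarity Hopf manifolds.** These are the compact manifolds $(\mathbb C^n\setminus0)/\Gamma$ with the metric $|dz|^2/|z|^2$, where $\Gamma\subset\mathbb R_{>0}\times U(n)$ is discrete and acts freely.

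### Results

**Theorem A.** *Every orthogonal complex structure on a flat torus, of any dimension, makes it a twistor torus.*

**Theorem B.** *Let $M$ be a compact conformally flat Hermitian manifold of complex dimension $n\ge3$. After a global conformal change, $M$ is either a similarity Hopf manifold or a flat manifold finitely covered by a twistor torus.*

**Theorem C.** *A Bochner-flat Hermitian manifold of dimension $n\ge3$ is either conformally flat or locally conformal to a Bochner–Kähler manifold. If it is compact, then after a global conformal change it is one of the following:*

1. *a Kähler quotient of $\mathbb{CP}^m\times\mathbb{CH}^{n-m}$, $0\le m\le n$, where the factors have opposite holomorphic sectional curvatures;*
2. *a flat manifold finitely covered by a twistor torus;*
3. *a similarity Hopf manifold.*

Conversely, all these manifolds are Bochner-flat, and those in (2) and (3) are conformally flat. So Theorem C lists all compact Hermitian manifolds with $n\ge3$ on which either twistor construction is integrable.

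**Corollary.** *A closed conformally flat manifold of dimension at least six admits no orthogonal complex structure unless its fundamental group is virtually $\mathbb Z$ or virtually $\mathbb Z^{\dim M}$.*

This excludes, for example, every conformally flat metric on $\#_k(S^1\times S^{2n-1})$ for $k\ge2$ and $n\ge3$.

### Previous results

* For $n=2$, Pontecorvo [P] classified the compact conformally flat Hermitian surfaces. Apostolov, Davidov and Muškarov [ADM] classified the self-dual ones. The product of $\mathbb{CP}^1$ with a hyperbolic curve shows that Theorem B fails for $n=2$.
* The compact Kähler case of Theorem C is due to Kamishima [K1] and Bryant [Br].
* The locally conformally Kähler case was treated by Vaisman [V1] for conformally flat metrics and by Kamishima [K2] for Bochner-flat ones. Bochner–Kähler uniformization is the basis of the recent papers [HW, CZ] on constant holomorphic sectional curvature.
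* The round $S^6$ has no orthogonal complex structure (Blanchard; LeBrun [L]). Neither does a compact conformally flat manifold of negative Yamabe type (Gauduchon [G2]).
* Khan, Yang and Zheng [KYZ] classified the orthogonal complex structures on flat tori for $n=3$. The case $n\ge4$ is recorded as open as recently as [GZ].

The new results are Theorem A for $n\ge4$, and Theorems B and C with no assumption on $d\omega$ or on the Yamabe type. The central step, in §§5–6, rules out non-elementary Kleinian groups.

## 2. Preliminaries

Let $\nabla$ be the Levi-Civita connection, and extend all tensors complex linearly. Since $T^{0,1}$ is isotropic and involutive, the Koszul formula gives $g(\nabla_{\bar u}\bar v,\bar w)=0$ for $(0,1)$ vector fields. Thus
$$\nabla_{\bar u}\bar v\in T^{0,1}.\tag{2}$$

**Lemma 1.** *(a) For an orthogonal complex structure on an open subset of $\mathbb R^{2n}$, the map $E:x\mapsto T^{0,1}_x\in Gr(n,\mathbb C^{2n})$ is holomorphic.*

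*(b) For an orthogonal complex structure on an open set $\Omega\subset S^{2n}\subset\mathbb R^{2n+1}$, the map*
$$\Phi:\Omega\to Gr(n+1,\mathbb C\oplus\mathbb C^{2n+1}),\qquad\Phi(x)=\mathbb C(1,x)\oplus T_x^{0,1},$$
*is a holomorphic immersion. If $H^2(\Omega;\mathbb R)=0$, every holomorphic map from a compact complex manifold to $\Omega$ is constant.*

*Proof.* A subbundle of a trivial bundle is holomorphic when it is closed under $(0,1)$-derivatives. So (a) follows from (2). On the sphere, $\partial_{\bar u}(1,x)=(0,\bar u)$, and $\partial_{\bar u}\bar v=\nabla_{\bar u}\bar v$ because $g(\bar u,\bar v)=0$. Hence $\Phi$ is holomorphic.

The only real vectors in $\Phi(x)$ are the multiples of $(1,x)$. If $v$ is real and $d\Phi(v)=0$, then $(0,v)\in\Phi(x)$, so $v=0$. Thus $\Phi$ induces a Kähler form on $\Omega$. If this form is exact, Stokes' theorem excludes compact analytic subsets of positive dimension. ∎

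We identify $S^{2n}$ with the set of null lines $\ell=\mathbb R(1,x)$ in Minkowski space. Then $\Phi(x)$ is the preimage of $T^{0,1}_x$ under $\ell^\perp_{\mathbb C}\to(\ell^\perp/\ell)_{\mathbb C}$. The construction is therefore equivariant under Möbius transformations.

Define the Lee form by $d\omega^{n-1}=(n-1)\theta\wedge\omega^{n-1}$. Let $s,s^*,s_C$ be the Riemannian, $*$- and Chern scalar curvatures, and let $T$ be the Chern torsion. We use the following known results.

**(F1)** [G1, V2, LY]. On a compact complex manifold with $n\ge2$, every Hermitian conformal class contains a *Gauduchon metric*: one with $\delta\theta=0$, or equivalently $\partial\bar\partial\omega^{n-1}=0$. Every Hermitian metric satisfies
$$s-s^*=2(n-1)\delta\theta+(n-1)^2|\theta|^2,\qquad 2\int_Ms_C=\int_Ms+\frac12\int_M|T|^2.\tag{3}$$
If $g$ is conformally flat, then $s^*=s/(2n-1)$, and so
$$s=(2n-1)\Big(\delta\theta+\frac{n-1}2|\theta|^2\Big).\tag{4}$$

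**(F2)** (Schoen–Yau [SY]; see also [LUY, CL].) Let $M$ be a closed conformally flat manifold of real dimension $N\ge6$ with $s\ge0$. The developing map identifies its universal cover with a domain in $S^N$ whose complement has Hausdorff dimension at most $(N-2)/2$.

**(F3)** [BDPP]. A projective manifold that is not uniruled has pseudo-effective canonical bundle.

The next lemma is a variant of an argument of X. Yang [Y].

**Lemma 2.** *Let $M$ be a compact Moishezon manifold without rational curves. Every Gauduchon metric on $M$ with $s\ge0$ is Kähler.*

*Proof.* Take a smooth projective modification $\hat M\to M$. It is not uniruled, so by (F3) $K_{\hat M}$ has a singular Hermitian metric of semipositive curvature. This gives such a metric on $K_M$ outside an analytic set of codimension at least two, and its plurisubharmonic weights extend across that set. Pairing the curvature current with $\omega^{n-1}$ gives $\int s_C\le0$. By (3), $T=0$. ∎

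## 3. Flat tori: proof of Theorem A

We first check that twistor tori are integrable. Locally $T^{0,1}$ is spanned by the constant $(0,1)$ fields of $J_0$ and by $V_{\mathbb C}$-valued fields that depend holomorphically on the point of $B$. These fields commute.

Now let $J$ be any orthogonal complex structure on $\mathbb T=\mathbb R^{2n}/L$. By Lemma 1(a), we have a holomorphic map
$$E:(\mathbb T,J)\to Gr(n,\mathbb C^{2n}).$$
By the theorems of Remmert and Sard, $E$ is a submersion over a smooth, dense, Zariski open subset of its image. Let $\mathbb T^\circ$ be the preimage of that subset. It is open, dense and connected.

Let $F\subset\mathbb T^\circ$ be a component of a fibre of $E$. Along $F$, the structure $J$ equals a constant $I$. So $F$ is also a compact complex submanifold of the *Kähler* torus $(\mathbb T,I)$.

The normal bundles of $F$ in $(\mathbb T,I)$ and in $(\mathbb T,J)$ are the same smooth complex vector bundle, and $dE$ trivializes it. This bundle is the pullback of the universal quotient bundle under the holomorphic Gauss map of $F\subset(\mathbb T,I)$. Hence that Gauss map pulls the Plücker Kähler form back to an exact semipositive form. Since $F$ is compact Kähler, the form vanishes and the Gauss map is constant. Thus $F$ is a translate of a subtorus.

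It follows that $\ker dE_x$ is spanned by lattice vectors for every $x\in\mathbb T^\circ$. There are only countably many such subspaces, and $\ker dE_x$ varies continuously. So it equals a fixed subspace $V$. By density, $J$ is invariant under translation by $V$ and preserves $V$ everywhere. Therefore
$$J_x=f(p(x))\oplus J_B(p(x))\quad\text{on }V\oplus V^\perp,$$
where $p:\mathbb T\to B=\mathbb R^{2n}/(V+L)$ is the projection.

The structure $J_B$ on $B$ is integrable, since $p$ is a surjective pseudoholomorphic submersion. The map $E$ descends to a holomorphic map on $B$ that is generically an immersion. Hence $B$ is Moishezon.

We claim that $J_B$ is constant. This is clear if $\dim_{\mathbb C}B\le1$. Otherwise, integrating (4) on the flat torus $B$ shows that its Lee form vanishes. Lemma 1(b), applied to the universal cover, shows that $B$ has no rational curves. By Lemma 2, $B$ is Kähler, so $J_B$ is parallel.

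Thus $B$ is a Moishezon complex torus, that is, an abelian variety. Finally, $f$ is holomorphic because $E$ is. ∎

## 4. Structures invariant under a contraction

**Proposition 3.** *Let $J$ be an orthogonal complex structure on $\Omega=\mathbb R^{2n}\setminus0$, with $n\ge3$. Suppose it is invariant under $\gamma=\lambda A$, where $0<\lambda<1$ and $A\in SO(2n)$. Then either $J$ or its image under the inversion $x\mapsto x/|x|^2$ is constant.*

*Proof.* Let $r_x$ be the reflection in $x^\perp$, and put
$$J'_x=r_xJ_xr_x,\qquad \Pi_x=\operatorname{span}(x,J_xx).$$
Then $J'_x=-J_x$ on $\Pi_x$ and $J'_x=J_x$ on $\Pi_x^\perp$. The matrix $J'_x$ is the value of the inverted structure at $x/|x|^2$. By Lemma 1(a), the $(0,1)$-spaces $E_x,E'_x$ of $J_x,J'_x$ both depend holomorphically on $x\in(\Omega,J)$.

**Step 1: a $\mathbb C^*$-action.** Let $\beta$ be the sum of the pullbacks of the standard Kähler form under $E$ and $E'$. It is closed and semipositive, and it descends to $\Omega/\langle\gamma\rangle\cong S^1\times S^{2n-1}$. There it is exact, so $\int\beta^n=0$ and hence $\beta^n\equiv0$. Thus $d(E,E')$ has a nonzero $J$-invariant kernel at every point.

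The orthogonal projection onto $\Pi_x$ is $\frac12(1+J_xJ'_x)$. Differentiating $\frac12(1+J_xJ'_x)x=x$ along a vector $v$ in the kernel gives $v\in\Pi_x$. So the kernel is exactly $\Pi_x$.

In particular $J$ is dilation invariant, so the Euler field is holomorphic. Since $J$ is also constant along the field $J_xx$, these two fields generate the free, proper, holomorphic $\mathbb C^*$-action
$$(a+ib)\cdot x=ax+bJ_xx.$$
Its orbits are the punctured planes $\Pi_x\setminus0$.

The quotient $Y$ is a compact complex manifold of dimension $n-1$. The map $(E,E')$ descends to an immersion of $Y$, so $Y$ is projective. The circle bundle $S^{2n-1}\to Y$ shows that $Y$ is simply connected and $H^2(Y;\mathbb Z)=\mathbb Z$. Hence $\operatorname{Pic}Y=\mathbb Zh$ with $h$ ample.

**Step 2: a birational morphism.** Regard $E,E'$ as holomorphic subbundles of $Y\times\mathbb C^{2n}$. Their sum $\mathcal P$ has rank $n+1$. Let $W=\mathbb P(\mathcal P)$ be its bundle of lines, which has dimension $2n-1$, and consider the tautological morphism
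$$\varphi:W\to\mathbb{CP}^{2n-1}.$$

The real vectors of $\mathcal P_{[x]}$ form the plane $\Pi_x$. So every real point of $\mathbb{CP}^{2n-1}$ has exactly one preimage. The real points are Zariski dense, and therefore $\varphi$ is birational.

The distinct prime divisors $\mathbb P(E)$ and $\mathbb P(E')$ both map into the irreducible quadric of null vectors. Since $\varphi$ is an isomorphism over the complement of a set of codimension at least two, at least one of them is exceptional. The rest of the argument is symmetric in $E$ and $E'$, so assume that $D=\mathbb P(E)$ is exceptional. It is the only exceptional prime divisor, because $W$ has Picard number two.

**Step 3: the canonical class.** Put $\zeta=c_1(\varphi^*\mathcal O(1))$, and write
$$c_1(E)=-ah,\qquad c_1(\mathcal P/E)=-bh.$$
Here $a\ge0$, because $E^*$ is globally generated. The divisor $D$ is the zero locus of $\mathcal O(-1)\to\mathcal P/E$, so $[D]=\zeta-bh$. As $D$ is exceptional,
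$$0=D\cdot\zeta^{2n-2}=1-b\,(h\cdot\zeta^{2n-2}).$$
The last intersection number is a nonnegative integer, so $b=1$.

Compute $K_W$ from the projective bundle structure and from $\varphi$. For some integer $m$,
$$-(n+1)\zeta+K_Y+(a+1)h=K_W=-2n\zeta+m(\zeta-h).$$
Thus $m=n-1$ and $-K_Y=(n+a)h$. By Kobayashi–Ochiai [KO], the index of a Fano manifold is at most its dimension plus one. Hence $a=0$, and $E$ is constant.

If instead $\mathbb P(E')$ is exceptional, then $E'$ is constant, which means that the inverted structure is constant. ∎

## 5. Symmetries from monodromy

Step 1 below uses differential invariants in the manner of Cartan, Gromov [Gr] and Dumitrescu [D]. The remaining steps show that the monodromy of the resulting fibration controls the symmetry algebra.

**Theorem 4.** *Let a connected complex linear algebraic group $G$ act algebraically on a projective manifold $Z$. Let $M$ be a compact complex manifold with universal cover $X$ and deck group $\Gamma$. Let $\Phi:X\to Z$ be a holomorphic immersion, equivariant for a homomorphism $\rho:\Gamma\to G$. Put*
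$$\mathfrak a=\{\xi\in\mathfrak g:\ \xi_Z(\Phi(x))\in d\Phi(T_xX)\text{ for all }x\in X\}.$$
*If $M$ is not Moishezon, there are a compact complex manifold $F$ and a nonconstant holomorphic map $F\to M$ such that:*

1. *the image $\Delta$ of $\pi_1(F)$ is normal in $\Gamma$;*
2. *$[\mathfrak h,\mathfrak h]\subset\mathfrak a$, where $\mathfrak h$ is the Lie algebra of the Zariski closure of $\rho(\Delta)$.*

*Proof.* The space $\mathfrak a$ is a Lie subalgebra normalized by $\rho(\Gamma)$. Let $A\subset G$ be the corresponding connected Lie subgroup, which need not be closed.

**Step 1: invariants.** For $\xi\in\mathfrak g$, let $\xi^\perp$ be the induced holomorphic section of $\Phi^*TZ/TX$. Then $\xi^\perp=0$ exactly when $\xi\in\mathfrak a$.

Fix a point of $X$. Since $\mathfrak g$ is finite dimensional, there is a $k$ such that vanishing of the $k$-jet of $\xi^\perp$ at that point implies $\xi\in\mathfrak a$. By semicontinuity, the same holds at every point outside a proper $\Gamma$-invariant analytic subset.

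Let $\mathcal J$ be the algebraic variety of $k$-jets of submanifolds of $Z$ of dimension $\dim M$. The immersion $\Phi$ lifts to an equivariant holomorphic map $j:X\to\mathcal J$. The Zariski closure $\mathcal V$ of $G\cdot j(X)$ is irreducible, because $G\times X$ is a connected complex manifold.

By Rosenlicht's theorem [R], some dense $G$-invariant Zariski open set $\mathcal V^\circ\subset\mathcal V$ has a morphism $q$ onto a variety, with fibres exactly the $G$-orbits. After shrinking, we may assume that $q$ is a submersion between smooth varieties and that its target is affine. Being $G$-invariant, $\mathcal V^\circ$ meets $j(X)$. The coordinates of $q\circ j$ are therefore $\Gamma$-invariant meromorphic functions on $X$. They define a meromorphic map $f:M\dashrightarrow\mathbb{CP}^d$.

We claim that, outside a proper analytic subset of $X$,
$$d\Phi(\ker df_x)=\mathfrak a\cdot\Phi(x).\tag{5}$$
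Indeed, $df(v)=0$ exactly when $dj(v)=\xi_{\mathcal J}(j(x))$ for some $\xi\in\mathfrak g$. Choose coordinates $(z,y)$ on $Z$ in which the germ of $\Phi$ at $x$ has image $\{y=0\}$, and write $\xi_Z=b\,\partial_z+c\,\partial_y$. In the jet coordinates $(z,y_\alpha)_{|\alpha|\le k}$, the germ of $j$ has image $\{y_\alpha=0\}$. Along it,
$$\xi_{\mathcal J}=b(z,0)\,\partial_z+\sum_{|\alpha|\le k}\partial_z^\alpha c(z,0)\,\partial_{y_\alpha}.$$
So $dj(v)=\xi_{\mathcal J}(j(x))$ means that $d\Phi(v)=\xi_Z(\Phi(x))$ and that the $k$-jet of $\xi^\perp$ vanishes at $x$. This proves (5).

**Step 2: the fibres.** Choose a smooth modification $\hat M\to M$ on which $f$ is holomorphic. Then $\pi_1(\hat M)=\Gamma$. Let $p:\hat M\to B$ be the connected part of the Stein factorization. As $M$ is not Moishezon, $\dim B<\dim M$.

Choose a smooth, dense, Zariski open set $B'\subset B$ over which $p$ is a submersion and on which $B\to\mathbb{CP}^d$ is an immersion. Then $p^{-1}(B')\to B'$ is a differentiable fibre bundle with compact connected fibres, and $\pi_1(p^{-1}(B'))\to\Gamma$ is onto. Hence the fundamental groups of all these fibres have one and the same normal image $\Delta\subset\Gamma$.

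Let $M^\circ\subset M$ be the complement of a proper analytic subset, chosen so that over $M^\circ$ the modification is an isomorphism, (5) holds, and $p$ takes values in $B'$. Let $x\in X$ lie over $M^\circ$, let $F$ be the corresponding fibre of $p$, and put $z=\Phi(x)$. The map $F\to M$ is nonconstant.

The set $F\cap M^\circ$ is the complement of a proper analytic subset of $F$, so its fundamental group surjects onto $\pi_1(F)$. Thus for each $\delta\in\Delta$ there is a path from $x$ to $\delta x$ covering a loop in $F\cap M^\circ$. By (5), the image $c(t)$ of this path under $\Phi$ satisfies
$$\dot c(t)=\xi(t)_Z(c(t)),\qquad \xi(t)\in\mathfrak a.$$
We can choose $\xi(t)$ piecewise smooth, since the spaces in (5) have constant dimension along the path. Integrating this equation in $A$ gives
$$\rho(\Delta)\,z\subset A\,z.\tag{6}$$

**Step 3: Zariski closure.** Let $N\subset G$ be the normalizer of $\mathfrak a$. It is an algebraic group containing $A$ and $\rho(\Gamma)$. Let $N_z$ be the stabilizer of $z$ in $N$. By (6), $\rho(\Delta)\subset AN_z$.

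The algebraic group $N_z$ has finitely many components. So the group $AN_z$ contains, with finite index, the connected Lie subgroup with Lie algebra $\mathfrak p=\mathfrak a+\mathfrak n_z$. Hence $\mathfrak h$ lies in the algebraic hull $\hat{\mathfrak p}$ of $\mathfrak p$.

Chevalley's theorem [Bo, 7.9] states that $[\hat{\mathfrak p},\hat{\mathfrak p}]=[\mathfrak p,\mathfrak p]$. Therefore
$$[\mathfrak h,\mathfrak h]\cdot z\subset\mathfrak p\cdot z=\mathfrak a\cdot z\subset d\Phi(T_xX).$$
The algebra $\mathfrak h$ does not depend on $x$, and $x$ ranges over a dense subset of $X$. So $[\mathfrak h,\mathfrak h]\subset\mathfrak a$. ∎

## 6. Proof of Theorem B

Choose a Gauduchon metric in the conformal class. By (4), $s\ge0$. By (F2), $M=\Omega/\Gamma$, where $\Omega\subset S^{2n}$ is the universal cover and $\Gamma\subset SO_0(2n+1,1)$ is discrete. The complement $\Lambda=S^{2n}\setminus\Omega$ satisfies
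$$\dim_H\Lambda\le n-1<2n-3.\tag{7}$$
Covering dimension is at most Hausdorff dimension, so Alexander duality gives $H^2(\Omega;\mathbb R)=0$. By Lemma 1(b),
$$\text{every holomorphic map from a compact complex manifold to }\Omega\text{ is constant.}\tag{8}$$
In particular $\Lambda\ne\emptyset$.

The set $\Lambda$ is the limit set of $\Gamma$. It contains the limit set because the action on $\Omega$ is properly discontinuous. Conversely, $\Lambda$ has empty interior, so each of its points is a limit of points $\gamma_ix_i$, with the $\gamma_i$ distinct and the $x_i$ in a compact subset of $\Omega$. Such a point lies in the limit set.

**If $\Lambda$ is one point,** then $\Gamma$ acts freely on $\mathbb R^{2n}$ by similarities, hence by isometries. Bieberbach's theorem and Theorem A give the flat case.

**If $\Lambda$ is two points,** place them at $0$ and $\infty$. By cocompactness, $\Gamma$ contains a contraction. By Proposition 3 we may assume that $J$ is constant. The inversion of a constant structure is not constant, so no element of $\Gamma$ exchanges $0$ and $\infty$. Thus $\Gamma\subset\mathbb R_{>0}\times U(n)$, and $M$ is a similarity Hopf manifold.

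**Otherwise $\Gamma$ is non-elementary.** We derive a contradiction in three steps.

**Step 1: $M$ is not Moishezon.** By (8), $M$ has no rational curves. If $M$ were Moishezon, it would be Kähler by Lemma 2. Then (1), with $\phi=0$, would give
$$0=R(u,w,\bar u,\bar w)=P(u,\bar u)+P(w,\bar w)$$
for all orthonormal $(1,0)$ vectors $u,w$. Since $n\ge3$ and $P$ is $J$-invariant, this forces $P=0$. So $M$ would be flat and $\Gamma$ virtually abelian, hence elementary.

**Step 2: $J$ has an $\mathfrak{so}(2,1)$ symmetry.** Apply Theorem 4 to the immersion $\Phi$ of Lemma 1, with $G=SO(2n+2,\mathbb C)$.

The group $\Delta$ is infinite. Otherwise a finite cover of $F$ would map nonconstantly to $\Omega$, contradicting (8). An infinite normal subgroup of a non-elementary Kleinian group is non-elementary, so $\Delta$ contains a discrete nonabelian free group. Its real Zariski closure has finitely many components and is non-amenable, so it has a noncompact Levi factor. By Theorem 4, the algebra
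$$\mathfrak r=\mathfrak a\cap\mathfrak{so}(2n+1,1)$$
contains a copy of $\mathfrak{sl}_2(\mathbb R)$.

The algebra $\mathfrak r$ is normalized by $\Gamma$. Its elements are conformal vector fields whose local flows preserve $\Phi(\Omega)$, and hence preserve $J$.

Consider the action of this $\mathfrak{sl}_2(\mathbb R)$ on Minkowski space. The sum of its positive weight spaces is isotropic, so it has dimension one. The representation is therefore a trivial one plus a single irreducible summand $Q$ of dimension two or three. The summand is nondegenerate, and the two-dimensional representation preserves no nonzero symmetric form. So $Q$ is a Lorentzian 3-space and $\mathfrak{so}(Q)\subset\mathfrak r$.

**Step 3: the contradiction.** Decomposing $\mathfrak r$ under $\mathfrak{so}(Q)$ gives
$$\mathfrak r=\mathfrak{so}(Q)\oplus(Q\wedge U)\oplus\mathfrak r_0,\qquad U\subset Q^\perp,\quad\mathfrak r_0\subset\mathfrak{so}(Q^\perp).$$

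Suppose $0\neq u\in U$. Then $\mathfrak r\supset\mathfrak{so}(Q\oplus\mathbb Ru)$, so $\mathfrak r\supset\mathfrak{so}(Q')$ for some spacelike 3-space $Q'$. These rotations vanish on a round sphere $S^{2n-3}$, which meets $\Omega$ by (7). At a point of the intersection their linearizations commute with $J$, and their images span a real 3-space. This space would be $J$-invariant, which is impossible. Hence $U=0$.

Since $\mathfrak{so}(Q^\perp)$ is compact, $\mathfrak{so}(Q)$ is now the span of the nilpotent matrices in $\mathfrak r$. So $\Gamma$ preserves $Q$, and hence the circle $C$ of null lines in $Q$. It follows that $\Lambda\subset C$.

Choose a spacelike plane $Q''\subset Q$. The rotation field of $Q''$ vanishes on the sphere $\Sigma\cong S^{2n-2}$ of null lines in $(Q'')^\perp$. Since $Q\cap(Q'')^\perp$ is timelike, $\Sigma$ misses $C$. Thus $\Sigma\subset\Omega$.

Each tangent space of $\Sigma$ is the kernel of the linearized rotation field, which commutes with $J$. So $\Sigma$ is a compact complex submanifold of $\Omega$. This contradicts (8) and proves Theorem B. The corollary follows at once. ∎

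## 7. The local dichotomy

We now prove the first assertion of Theorem C. Compactness is not used in this section.

Let $\psi$ be the primitive part of $\partial\omega$. For $(1,0)$ vectors $u,w,v$, put $t(u,w,\bar v)=d\omega(u,w,\bar v)$. The form $\nabla_x\omega$ has no $(1,1)$-part, and by (2) the tensor $\nabla\omega$ has no $(3,0)$-part. So its only components are
$$(\nabla_{\bar v}\omega)(u,w)=t(u,w,\bar v)\tag{9}$$
and their conjugates.

Call a triple $(u,w,\bar v)$ *admissible* if $v\ne0$ and $g(u,\bar v)=g(w,\bar v)=0$. On such triples $t=\psi$. The primitive $(2,1)$-forms make up an irreducible $U(n)$-module. Since $n\ge3$, it follows that $\psi\ne0$ at a point exactly when $t$ is nonzero on some admissible triple there.

**Lemma 5.** *A Bochner-flat Hermitian manifold is conformally flat on the open set $\mathcal U=\{\psi\ne0\}$.*

*Proof.* Suppose that on the span of complex vectors $a,b,c$ we have
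$$(\nabla_xR)(y,z,y,z)=\alpha_x(y,z)\,\eta(y,z)$$
for 2-forms $\alpha_x$ and $\eta$. The second Bianchi identity gives
$$(\nabla_aR)(b,c,b,c)+(\nabla_bR)(c,a,b,c)+(\nabla_cR)(a,b,b,c)=0.$$
By polarization, this reads
$$\big[2\alpha_a(b,c)+\alpha_b(c,a)+\alpha_c(a,b)\big]\eta(b,c)+\alpha_b(b,c)\eta(c,a)+\alpha_c(b,c)\eta(a,b)=0.\tag{10}$$

Both $g$ and $\omega$ vanish on the span of an admissible triple. By (1), we can apply (10) there with $\alpha=\nabla\omega$ and $\eta=\phi$. Take $(a,b,c)=(\bar v,u,w)$ and then $(a,b,c)=(w,u,\bar v)$. Using (9), we obtain
$$t(u,w,\bar v)\,\phi(u,w)=0,\qquad t(u,w,\bar v)\,\phi(u,\bar v)=0.$$

The admissible triples at a point form a connected complex manifold, on which all these factors are holomorphic. So at a point of $\mathcal U$, we have $\phi(u,w)=\phi(u,\bar v)=0$ for all admissible triples. Hence $\phi=f\omega$ on $\mathcal U$, for some function $f$.

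We can now apply (10) on any $g$-isotropic subspace, with
$$\alpha_x=df(x)\,\omega+2f\,\nabla_x\omega,\qquad\eta=\omega.$$
Choose orthonormal $u,w,v$ with $t(u,w,\bar v)\ne0$, and put
$$a=\bar v,\qquad b=u+\varepsilon\bar w,\qquad c=w-\varepsilon\bar u.$$
Their span is $g$-isotropic. Moreover $\omega(c,a)=\omega(a,b)=0$, while $\omega(b,c)\ne0$ for $\varepsilon\ne0$. So the bracket in (10) vanishes. Letting $\varepsilon\to0$ gives $4f\,t(u,w,\bar v)=0$. Thus $\phi=0$ on $\mathcal U$. ∎

**Lemma 6.** *The set $\mathcal U$ is empty or dense.*

*Proof.* Let $D=\nabla-\frac12J\nabla J$, which is a Hermitian connection. We claim that
$$|D^{1,0}\psi|\le C_n(|\psi|+|\theta|)\,|\psi|.\tag{11}$$

First consider a flat metric. For $(1,0)$ vectors $z,u,w,v$,
$$(\nabla^2_{z,\bar v}\omega)(u,w)=(\nabla^2_{\bar v,z}\omega)(u,w).$$
Replacing the outer derivative by $D$ changes each side by terms quadratic in $\nabla\omega$. As $D$ preserves types, the left side becomes $(D_zt)(u,w,\bar v)$ and the right side becomes zero. Hence $|D^{1,0}\psi|\le C_n|\nabla\omega|^2$ for a flat metric.

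Now let $x\in\mathcal U$. Möbius transformations realize every 1-jet of a conformal factor. So by Lemma 5 there is a flat metric $\hat g=e^{2f}g$ near $x$ with $f(x)=0$ and $df_x=-\theta_x/2$. Its Lee form vanishes at $x$, so $|\hat\nabla\hat\omega|\le C_n|\psi|$ there. Also $\hat\psi=e^{2f}\psi$, and $\hat D-D$ is linear in $df$. This proves (11) on $\mathcal U$.

The inequality is trivial on the interior of the complement of $\mathcal U$, so it holds everywhere by continuity.

On each complex line in a coordinate ball, (11) gives $|\bar\partial\bar\psi|\le C|\bar\psi|$ locally, in any smooth trivialization. By the Carleman similarity principle [FHS, §2], a vector-valued solution of this inequality on a disc that vanishes on an open set vanishes identically. So if $\psi$ vanishes on an open subset of $M$, it vanishes everywhere. ∎

If $\mathcal U$ is dense, the Weyl tensor vanishes everywhere. If $\mathcal U$ is empty, then $d\omega=\theta\wedge\omega$. Hence $d\theta\wedge\omega=0$, and $d\theta=0$ because $n\ge3$. So $g$ is locally conformal to Kähler metrics, and these are Bochner-flat by conformal invariance. This proves the dichotomy.

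## 8. End of the proof of Theorem C

Let $M$ be compact and Bochner-flat. By §7 and Theorem B, we may assume that $d\omega=\theta\wedge\omega$ with $\theta$ closed.

If $\theta$ is exact, $M$ is conformal to a compact Bochner–Kähler manifold. By [K1] and [Br, §4], such a manifold is either flat or as in case (1).

Suppose $\theta$ is not exact. This case is treated in [K2]; we include a short proof that $M$ is conformally flat. The universal cover carries a Bochner–Kähler metric on which the deck group acts by homotheties, not all of them isometries.

We use Bryant's structure equations [Br, §2]. A Bochner–Kähler metric determines a Hermitian endomorphism $H$, a $(1,0)$ vector field $\tau$ and a real function $V$. The tensor $H$ depends linearly on the curvature and determines it. With $\sigma=\operatorname{tr}H$ and $\vartheta$ the unitary coframe,
$$\nabla H=\tau\vartheta^*+\vartheta\tau^*,\qquad\nabla\tau=(H^2+\sigma H+V)\vartheta,$$
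$$dV=\sigma(\tau^*\vartheta+\vartheta^*\tau)+\tau^*H\vartheta+\vartheta^*H\tau.$$
Put
$$q(\lambda)=\lambda^2+\sigma\lambda+V+\tau^*(\lambda-H)^{-1}\tau.$$
The structure equations give $dq=q\mu$ and $d\log\det(\lambda-H)=-\mu$, where
$$\mu=\tau^*(\lambda-H)^{-1}\vartheta+\vartheta^*(\lambda-H)^{-1}\tau.$$
So $q(\lambda)\det(\lambda-H)$, Bryant's characteristic polynomial, has constant coefficients.

Multiplying the metric by $c$ multiplies the coefficient of $\lambda^{n+2-k}$ by $c^{-k}$. A non-isometric homothety therefore forces
$$q(\lambda)=\frac{\lambda^{n+2}}{\det(\lambda-H)}.\tag{12}$$

Suppose the least eigenvalue $\lambda_0$ of $H$ were negative at some point. By (12), $q$ would have a pole at $\lambda_0$ and no zero on $(-\infty,\lambda_0)$. By the definition of $q$, however, $q\to+\infty$ as $\lambda\to-\infty$ and $q\to-\infty$ as $\lambda\uparrow\lambda_0$. This is a contradiction, so $H\ge0$.

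Expanding (12) at infinity gives $V=\frac12(\sigma^2+\operatorname{tr}H^2)\ge0$. By the structure equations, $\operatorname{div}\operatorname{grad}\sigma$ is a positive constant times
$$\operatorname{tr}H^2+\sigma^2+nV\ \ge\ \sigma^2.$$
Since $\sigma\ge0$, it follows that $\operatorname{div}\operatorname{grad}(\sigma^{n-1})\ge c_n\sigma^n$ with $c_n>0$.

The $(2n-1)$-form $*\,d(\sigma^{n-1})$ is invariant under homotheties, so it descends to $M$. Stokes' theorem gives $\sigma\equiv0$, and hence $H=0$. Thus $M$ is conformally flat, and Theorem B completes the proof. ∎
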